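\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\HD}{\operatorname{Hdim}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\T}{\mathcal T}
\newcommand{\ii}{\mathbf i}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\PMod}{\operatorname{PMod}}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}

\begin{document}

\title[Non-conical limit points and ergodic measures]{Hausdorff dimension of non-conical limit sets in the Thurston boundary and the number of ergodic measures}
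\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37D40, 37E35, 57K20, 30F60}
\keywords{Non-conical points, measured laminations, non-unique ergodicity, Hausdorff dimension, mapping class groups}

\begin{abstract}
We compute the Hausdorff dimension of the non-conical limit set of the mapping class group, stratified by the number of ergodic measures. On a surface of genus $g$ with $n$ punctures, the following subsets of the Thurston boundary have the stated Hausdorff codimension.
\begin{itemize}
\item Minimal filling laminations with exactly $k$ ergodic measures: $\frac12\lfloor k/2\rfloor$, for every $1\le k\le 3g-3+n$.
\item Directions of Teichm\"uller rays along which the $j$-th shortest curve has length tending to zero: $j/2$, for $2j\le 3g-3+n$.
\end{itemize}
The first statement answers, for measured laminations, a question that Chaika and Masur raised for interval exchanges.
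\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Sigma$ be an oriented surface of genus $g$ with $n$ punctures and complexity $\xi=3g-3+n\ge2$. Fix a point $o$ in its Teichm\"uller space $\T$. The Teichm\"uller rays from $o$ are parametrized, through their vertical laminations, by the Thurston boundary $\PML$, a piecewise linear sphere of dimension $2\xi-1$. A ray is \emph{recurrent} if its image in moduli space visits some compact set at arbitrarily large times, and \emph{escaping} otherwise. The corresponding points of $\PML$ are the \emph{conical} and \emph{non-conical} limit points of the mapping class group. We write $\Lambda^{nc}$ for the set of the latter.

In negative curvature, Mj and Yang \cite{MY25} proved that the non-conical limit set has maximal Hausdorff dimension for several classes of groups, among them the finitely generated geometrically infinite Kleinian groups. Their trees of limit points can also be built in Teichm\"uller space, but there they yield no dimension estimate, since no suitable visual metric is available. Indeed, the action on $\PML$ is far from conformal.

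The set $\Lambda^{nc}$ also carries a structure with no counterpart in negative curvature. A minimal filling lamination supports a finite number of ergodic transverse measures, up to scale. This number is at most $\xi$ \cite{Lev83,Pap86}, and the bound is attained \cite{Gab09}. If the number exceeds one, the lamination is non-conical \cite{Mas92}. Let $\EE_k\subset\PML$ be the set of minimal filling measured laminations whose support carries exactly $k$ ergodic measures. The following question was asked for interval exchanges by Chaika and Masur \cite[\S1]{CM20}.

\begin{quest}\label{qn}
What is the Hausdorff dimension of $\EE_k$ for each $k$?
\end{quest}

\subsection{Statement of results: ergodic measures}
Our main theorem is a complete answer. Hausdorff dimension, denoted by $\HD$, is measured in any piecewise linear chart.

\begin{thm}\label{thm-main}
For every $1\le k\le 3g-3+n$,
\[
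\HD(\EE_k)=6g-7+2n-\frac12\Big\lfloor\frac k2\Big\rfloor .
\]
\end{thm}

Thus the dimension drops only at every second value of $k$. On a closed surface of genus three, for example, the dimensions of $\EE_1,\dots,\EE_6$ are $11,\ 10\frac12,\ 10\frac12,\ 10,\ 10,\ 9\frac12$. In genus two, laminations with the largest possible number of ergodic measures already have the dimension of the whole non-conical limit set. The reason is that a short separating curve creates room for two additional measures: one on the new side, and one in the flat cylinder around the curve.

\subsection{Statement of results: escaping rays}
Let $\DD_j\subset\PML$ be the set of directions of rays from $o$ along which the length of the $j$-th shortest simple closed geodesic tends to zero. Equivalently, every accumulation point of the ray in the Deligne--Mumford compactification has at least $j$ nodes. By Mumford's compactness theorem, $\DD_1=\Lambda^{nc}$.

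\begin{thm}\label{thm-depth}
We have $\HD(\DD_j)\le 6g-7+2n-j/2$ for all $1\le j\le\xi$, with equality if $2j\le\xi$.
\end{thm}

In particular $\Lambda^{nc}$ has codimension $1/2$, in contrast with the maximality results of \cite{MY25}.

We recall the earlier work. The first minimal, non-uniquely ergodic examples go back to Veech, and Keane \cite{Kea77} gave an interval exchange on four intervals. Masur \cite{Mas82} and Veech \cite{Vee82} proved that almost every lamination is uniquely ergodic, which is the case $k=1$ of Theorem~\ref{thm-main}. Masur and Smillie \cite{MS91} showed that the non-ergodic directions of a typical flat surface have positive dimension, and Masur \cite{Mas92} bounded this dimension by $1/2$. The value $1/2$ was obtained by Cheung \cite{Che03} for certain slit tori, by Athreya and Chaika \cite{AC15} in $\mathcal H(2)$, by Chaika and Masur \cite{CM20} in the hyperelliptic components, and by Wei \cite{Wei26} in further components of $\mathcal H(g-1,g-1)$. These results concern the dimension of the whole non-uniquely ergodic set, and correspond to $k=2$. Laminations with more ergodic measures are constructed in \cite{Gab09,BLMR20}, without dimension estimates. The emphasis here is on $k\ge3$, where we know of no earlier sharp lower bound, and on $k\ge4$, where the upper bound also goes beyond Masur's. We do not treat interval exchanges in a fixed Rauzy class, where the prescribed singularities restrict the available degenerations.

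\subsection{Proof ingredients: short curves, loops, and slices}
Put $h=2\xi$ and $j=\lfloor k/2\rfloor$.

\smallskip
\noindent\emph{The upper bound.} A stable surface with $a$ nodes has at most $a+1$ components. We show that in the limit along a ray, each component and each node accommodates at most one ergodic measure. This extends a criterion of McMullen \cite{McM13} to the case where area is lost in the nodes. So $k$ ergodic measures force $j$ short curves at all large times. Each short curve lowers the exponential growth rate of trajectories by one, a principle due to Eskin and Mirzakhani \cite{EM11} (see also \cite{EMR19}); we include a short proof of the form we need. Since time $s$ corresponds to scale $e^{-2s}$ in $\PML$, the codimension is at least $j/2$.

\smallskip
\noindent\emph{The tree.} For the lower bound we follow the looping and bridging scheme of \cite{MY25}, which originates in \cite{BJ97,FM01}. Choose $j$ disjoint curves whose complement has $k-j$ components that are not pairs of pants. These components and the $j$ annuli are $k$ disjoint regions. A loop is a large mapping class acting in all $k$ regions at once. A bridge is a fixed mapping class that replaces the $j$ curves. The bridge mixes the regions only in a triangular pattern, so that staggering the sizes of the loops keeps $k$ measures apart. The use of large twists for this purpose comes from \cite{Gab09,LLR18,BLMR20}. The ends of the tree are simplices of dimension $k-1$ in $\PML$.

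\smallskip
\noindent\emph{The dimension.} The cells of the tree have very different widths in different directions, so they cannot be compared with balls. We use two substitutes, in the spirit of the Ledrappier--Young formula \cite{LY85}. First, Thurston's symplectic form shows that the entire loss of volume takes place along a fixed family of parallel $j$-planes, on which all cells are as narrow as possible. Second, loops can be chosen so that the rate at which cells collapse onto simplices is much larger than the loss of growth caused by this choice.

\smallskip
\noindent\textbf{Organization of the paper.} Section~\ref{sec-prel} collects facts on measured laminations. The upper bounds are proved in Section~\ref{sec-upper}. Section~\ref{sec-loops} produces loops in a subsurface, and Section~\ref{sec-tree} assembles them into a tree and identifies its ends. In Section~\ref{sec-dim} we estimate the dimension of the ends and deduce the two theorems.

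\section{Preliminaries}\label{sec-prel}

From now on the surface enters only through $\xi$ and $h=2\xi$, and the letters $g,n$ are free for other uses. This section applies to any surface with $\xi\ge1$. Curves are simple, essential and non-peripheral. The letter $C$ denotes positive constants that may change from line to line, and $\asymp$, $O(\cdot)$ have their usual meaning.

\subsection{Norms on measured laminations}
We identify $\lambda\in\ML$ with the function $\ii(\lambda,\cdot)$ on curves, where $\ii$ is the intersection number. Linear combinations and inequalities between laminations are understood in this sense. Let $\mathcal B$ be the linear span of $\ML$. If $\ii(\lambda,\mu)=0$, then $\lambda+\mu\in\ML$.

Two laminations \emph{fill} if no nonzero lamination has zero intersection with both. A lamination $\lambda$ is \emph{arational} (minimal and filling) if $\ii(\lambda,\alpha)>0$ for every curve $\alpha$. In that case $\{\mu:\ii(\lambda,\mu)=0\}$ is the cone of transverse measures on its support, and the extremal rays of this cone are the ergodic measures.

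For $X\in\T$ and $F\in\mathcal B$, set
\[
\|F\|_X=\sup_\alpha\frac{|F(\alpha)|}{\Ext_X(\alpha)^{1/2}},
\]
where $\Ext$ is extremal length. By \cite{GM91}, $\|\lambda\|_X=\Ext_X(\lambda)^{1/2}$ for $\lambda\in\ML$. Hence
\[
|\ii(\lambda,\mu)-\ii(\lambda',\mu)|\le\|\lambda-\lambda'\|_X\|\mu\|_X ,
\]
and for every $\mu$ there is $\lambda$ with $\|\lambda\|_X=1$ and $\ii(\lambda,\mu)=\|\mu\|_X$. Kerckhoff's formula \cite{Ker80} for the Teichm\"uller distance gives
\begin{equation}\label{eq-ker}
\|F\|_Y\le e^{d(X,Y)}\|F\|_X .
\end{equation}
We write $\|\cdot\|=\|\cdot\|_o$, and $F=F'+O(a)$ means $\|F-F'\|\le Ca$. A mapping class $g$ acts linearly on $\mathcal B$, and its operator norm is
\[
|g|=|g^{-1}|=e^{d(o,go)}=\sup_{\lambda\in\ML\setminus0}\|g\lambda\|/\|\lambda\| .
\]
We give $\ML$ the metric $\|\lambda-\mu\|$ and Thurston's invariant measure $\vol$. The cone over a subset of $\PML$ has Hausdorff dimension one more than the subset.

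\subsection{Dehn--Thurston coordinates}
The next facts can be found in \cite{FLP,PH92}; for the Lipschitz bound on intersection numbers see \cite{LS04}.

\begin{lem}\label{lem-DT}
Let $P=(P_1,\dots,P_\xi)$ be a pants decomposition, with Dehn--Thurston coordinates $(m_i,t_i)\in\R^2/\pm$, where $m_i=\ii(\cdot,P_i)$.
\begin{enumerate}
\item The coordinates give a homogeneous bi-Lipschitz homeomorphism $\ML\to(\R^2/\pm)^\xi$. It takes $\vol$ to a fixed multiple of Lebesgue measure, and integral multicurves to integer points.
\item The Dehn twist $T_{P_i}$ replaces $t_i$ by $t_i+m_i$ and fixes the other coordinates. If $m_i=0$, then $|t_i|$ is the weight of $P_i$ in the lamination.
\item There is a finite set $M$ of curves such that $\|\lambda-\mu\|\asymp\max_{\beta\in M}|\ii(\lambda,\beta)-\ii(\mu,\beta)|$.
\end{enumerate}
\end{lem}

It follows that $|g|\asymp\max_{\beta\in M}\|g\beta\|$. Since $gM$ determines $g$ up to boundedly many choices,
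\begin{equation}\label{eq-poly}
\#\{g:|g|\le L\}\le CL^C .
\end{equation}
We also use the twist inequality \cite[Appendix A]{FLP}: for a curve $\delta$ and an integer $E\ge0$,
\begin{equation}\label{eq-twist}
\|T_\delta^E\lambda-E\,\ii(\lambda,\delta)\,\delta\|\le\|\lambda\| .
\end{equation}

Fix coordinates for one pants decomposition of each topological type, and transport them to every other pants decomposition by some mapping class. A \emph{model} is a triple $Z=(P,y,\theta)$ with $y_i\in\{1,2,4,\dots\}$ and $\theta_i\in y_i^2\Z$. It defines
\[
\|\lambda\|_Z=\max_{i}\ \max\big\{y_im_i,\ |t_i-\theta_im_i|/y_i\big\},\qquad G(Z)=y_1\cdots y_\xi\ge1 .
\]

\begin{lem}[Minsky {\cite[Theorem 4.2]{Min96}}; see also {\cite[\S5]{ABEM12}}]\label{lem-minsky}
To each $X\in\T$ one can assign a model $Z(X)$ such that $\|\lambda\|_X\asymp\|\lambda\|_{Z(X)}$ for all $\lambda\in\ML$, with constants depending only on $\Sigma$.
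\end{lem}

Here $P$ is a pants decomposition of bounded length on $X$, and $y_i^{-2}$ and $\theta_i$ are its rounded Fenchel--Nielsen length and twist parameters. The rounding changes $\|\cdot\|_Z$ by a bounded factor. Note that $\|P_i\|_Z=1/y_i$, while all other curves have $\|\cdot\|_Z\ge1$. Note also that
\begin{equation}\label{eq-ball}
\vol\{\lambda:\|\lambda\|_Z\le a\}=Ca^h
\end{equation}
with $C$ independent of $Z$.

\subsection{Train track charts}
\begin{lem}[{\cite[\S\S3.1, 3.2, 3.4]{PH92}}]\label{lem-chart}
There are nonempty open cones $U,U^*\subset\ML$, an $h$-dimensional vector space $V$ and a bounded linear map $\Phi:\mathcal B\to V$ with the following properties.
\begin{enumerate}
\item $\Phi$ is a bi-Lipschitz homeomorphism from $U$ to an open convex cone, and takes $\vol$ to Lebesgue measure.
\item For $y\in U^*$, the function $\ii(\cdot,y)$ on $U$ is linear in this chart. The functionals obtained from any nonempty open subset of $U^*$ span the dual of $V$.
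\item There is a symplectic form $\omega$ on $V$ with $|\omega(\Phi\lambda,\Phi\mu)|\le\ii(\lambda,\mu)$ for $\lambda,\mu\in U$.
\end{enumerate}
\end{lem}

Indeed, let $U$ be the interior of the cone of a complete train track, and $U^*$ the interior of the cone of its dual track. Take for $\Phi$ the evaluation at $h$ curves of $U^*$ that give a basis in (2). The form $\omega$ is Thurston's. It counts crossings with signs, and two curves carried by the track can be put in minimal position while remaining carried, which gives (3). We identify $U$ with $\Phi(U)$.

\section{Hausdorff dimension of non-conical points: the upper bound}\label{sec-upper}

For $\lambda\in\ML\setminus0$, let $q$ be the unit area quadratic differential on $o$ whose vertical lamination is proportional to $\lambda$. Let $(X_s,q_s)$ be obtained by stretching horizontally by $e^s$ and vertically by $e^{-s}$. Then $\|\lambda\|_{X_s}=e^{-s}\|\lambda\|$.

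\subsection{Ergodic measures and short curves}

\begin{prop}\label{prop-nodes}
Let $\lambda$ be arational and a sum of $k$ nonzero, pairwise non-proportional ergodic measures. Suppose that $s_n\to\infty$ and that $X_{s_n}$ converges to a stable surface with $a$ nodes and $a'$ irreducible components. Then $k\le a+a'$. Consequently $[\lambda]\in\DD_{\lfloor k/2\rfloor}$ if $k\geq2$.
\end{prop}

\begin{proof}
The last assertion follows from the first, because $a'\le a+1$.

The ergodic measures are mutually singular. So, up to a null set, the surface is partitioned into $k$ measurable unions of vertical leaves, each of positive area. We call them \emph{colours}. On the orientation double cover of $q$, let $\Delta(r)$ be the supremum over $|u|\le r$ of the area of the set of points whose colour is changed by the time $u$ map of the horizontal flow. This flow preserves area, so it is continuous on $L^1$, and $\Delta(r)\to0$ as $r\to0$. In the metric $q_s$ we obtain:
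\begin{itemize}
\item[($*$)] moving horizontally by $u_1$, and then vertically by any amount, changes the colour only on a set of area at most $\Delta(e^{-s}|u_1|)$.
\end{itemize}
Call a sequence of subsets \emph{monochrome} if, up to area $o(1)$, its $n$-th term has a single colour. Fix $\varepsilon>0$ smaller than the area of every colour. After passing to a subsequence, we shall find at most $a+a'$ monochrome sequences that cover all but $\varepsilon$ of the area. This proves the proposition.

\smallskip
\textbf{Step 1: the collars.} Each node corresponds to an annulus $\{0<\operatorname{Re}\zeta<\ell_n\}/2\pi\sqrt{-1}\,\Z$ in $X_{s_n}$, with $\ell_n\to\infty$. Write $q_{s_n}=\varphi_n(\zeta)\,d\zeta^2$ there, and let $d(\zeta)$ be the distance to the boundary of the annulus. Since $\int|\varphi_n|\le1$, the Fourier expansion gives
\[
|\varphi_n(\zeta)-\kappa_n|\le Ce^{-d(\zeta)}\quad\text{for } d(\zeta)\ge1,\qquad |\kappa_n|\,\ell_n\le1,
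\]
where $\kappa_n$ is the constant term. If $\kappa_n\ell_n\to0$, the region $\{d\ge d_0\}$ has area at most $Ce^{-d_0}+o(1)$, and we discard it.

Otherwise we may assume that $|\kappa_n|\ell_n$ is bounded below. The region $\{d_0\le d\le3\log\ell_n+1\}$ again has area at most $Ce^{-d_0}+o(1)$. On $\{d\ge3\log\ell_n\}$ we have $\varphi_n/\kappa_n=1+O(\ell_n^{-2})$. So a primitive of $(\varphi_n/\kappa_n)^{1/2}$ is injective and is $O(1/\ell_n)$-close to $\zeta$ on a fundamental domain. Hence the remaining region is, up to area $o(1)$, a flat cylinder of $q_{s_n}$, with circumference $c_n\to0$ and height at most $1/c_n$.

We claim that these cylinders are monochrome. If $\alpha_n$ is the core curve, then $c_n\ge e^{s_n}\ii(\lambda,\alpha_n)/\|\lambda\|$, so $\ii(\lambda,\alpha_n)\to0$. As $\lambda$ is arational, the $\alpha_n$ leave every finite set, and their $q$-lengths tend to infinity. These lengths are at most $e^{s_n}c_n$. Thus $e^{-s_n}/c_n\to0$.

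Develop the cylinder to a strip in the plane, and take two points $x,x'$ of the cylinder at distance at least $2c_n$ from its boundary. If the core is closer to vertical than to horizontal, choose lifts such that $u=x'-x$ has $|u_2|\le c_n$. Otherwise choose lifts with $|u_1|\le c_n$. In both cases $|u_1|\le C/c_n$, the vector $u$ ranges over a set of bounded area, and the path from $x$ to $x'$ made of a horizontal and then a vertical segment stays in the strip. By ($*$) and Fubini's theorem, the pairs $(x,x')$ of different colours have measure at most $C\Delta(Ce^{-s_n}/c_n)+o(1)=o(1)$. This proves the claim.

\smallskip
\textbf{Step 2: the components.} The Fourier estimate also shows that small neighbourhoods of the punctures have uniformly small area. Outside these neighbourhoods and the regions $\{d\ge d_0\}$, the surfaces converge to compact subsets of the $a'$ components. Along a subsequence, $q_{s_n}$ converges locally uniformly to a holomorphic differential $q_\infty$ on each component. If $q_\infty=0$, the compact subset has area $o(1)$. Otherwise, up to small area, it is covered by a connected finite union of open $q_\infty$-squares with horizontal and vertical sides. These are limits of $q_{s_n}$-squares. Each of those is monochrome by ($*$) and Fubini's theorem, and overlapping squares have the same colour. So each component contributes at most one monochrome sequence. Taking $d_0$ large finishes the proof.
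\end{proof}

\subsection{Counting trajectories}

\begin{lem}\label{lem-count}
Let $R\ge1$ and $X\in\T$. Suppose that $Z(X)$ has $y_i\ge e^R$ for at least $j$ indices $i$. Let $\mathcal Z$ be the set of models $Z(Y)$ with $d(X,Y)\le R$. Then
\[
\sum_{Z'\in\mathcal Z}G(Z')\le CR^\xi e^{(h-j)R}\,G(Z(X)),
\]
where $C$ depends only on $\Sigma$. Without the assumption on $Z(X)$, the same holds with $j=0$.
\end{lem}

\begin{proof}
Fix a pants decomposition $P'$ that occurs in $\mathcal Z$, and put $n_i=\|P_i'\|_X$. Let $(P',y',\theta')=Z(Y)\in\mathcal Z$. By Lemma~\ref{lem-minsky} and \eqref{eq-ker},
\[
e^{-R}n_i/C\le 1/y_i'\le Ce^Rn_i .
\]
So there are at most $CR$ choices for each $y_i'$, and $e^R/(n_iy_i')\ge1/C$. Choose $\lambda$, depending only on $X$ and $P_i'$, with $\|\lambda\|_X=1$ and $\ii(\lambda,P_i')=n_i$. Then $\|\lambda\|_Y\le e^R$, whence
\[
|t_i(\lambda)-\theta_i'n_i|\le Ce^Ry_i' .
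\]
As $\theta_i'\in y_i'^2\Z$, this leaves at most $Ce^R/(n_iy_i')$ choices for $\theta_i'$. The models with pants decomposition $P'$ therefore contribute at most $CR^\xi\prod_ie^R/n_i$ to the sum.

Since $e^R/n_i\ge1/C$, there are at least $\prod_ie^R/n_i$ multicurves $\sum w_iP_i'$ with integers $1\le w_i\le Ce^R/n_i$. They have $\|\cdot\|_X\le Ce^R$, and each of them determines $P'$. So the sum is at most $CR^\xi$ times the number of integral multicurves with $\|\cdot\|_{Z(X)}\le Ce^R$. Counting integer points bounds this number by
\[
C\prod_{i=1}^\xi\big(1+e^R/y_i\big)\,e^Ry_i\le Ce^{(h-j)R}\,G(Z(X)).\qedhere
\]
\end{proof}

\begin{prop}\label{prop-upper}
The set of $\lambda\in\ML$ such that $\lambda\le\bar\lambda$ for some $\bar\lambda$ with $[\bar\lambda]\in\DD_j$ has Hausdorff dimension at most $h-j/2$.
\end{prop}

\begin{proof}
Fix $R\ge1$. For an integer $T$, let $\mathcal X_T$ consist of those $\lambda$ for which $\bar\lambda$ can be chosen with $\|\bar\lambda\|\le T$ and such that, along its ray, $Z(X_s)$ has at least $j$ indices with $y_i\ge e^{2R}$ for all $s\ge T$. The sets $\mathcal X_T$ cover the set in question.

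Let $\mathcal Z_n$ be the set of models $Z(X_{nR})$ arising from these rays. Two points with the same model are at distance at most some $C_0$, by Kerckhoff's formula. Assume $R\ge C_0$, and apply Lemma~\ref{lem-count}, with radius $R+C_0$, to one point for each model of $\mathcal Z_n$. By induction,
\[
\#\mathcal Z_n\le\sum_{Z\in\mathcal Z_n}G(Z)\le C_{T,R}\,\big(CR^\xi e^{(h-j)R}\big)^n .
\]
Put $r=e^{-2nR}$, and let $\|\mu-\lambda\|\le r$ with $\lambda\in\mathcal X_T$. By \eqref{eq-ker},
\[
\|\mu\|_{X_{nR}}\le\|\bar\lambda\|_{X_{nR}}+e^{nR}r\le(T+1)e^{-nR}.
\]
By \eqref{eq-ball}, the $r$-neighbourhood of $\mathcal X_T$ thus has volume at most $C_{T,R}(CR^\xi e^{-jR})^n$. Balls of radius $r$ have volume at least $r^h/C$, so
\[
\HD(\mathcal X_T)\le h-\frac j2+\frac{\log(CR^\xi)}{2R}.
\]
Now let $R\to\infty$.
\end{proof}

\section{Counting loops in a subsurface}\label{sec-loops}

In this section $W$ is a punctured surface of positive complexity, $h_W=\dim\ML(W)$, and the objects of Section~\ref{sec-prel} refer to $W$. We write $\PMod(W)$ for the pure mapping class group. The goal is to find many mapping classes that are very close to linear maps of rank one.

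\subsection{Mapping classes of approximate rank one}

\begin{defn}
A mapping class $f$ has \emph{rank one up to $\theta$}, with data $(s,\nu^+,\nu^-)$, if $s>0$, the $\nu^\pm$ are laminations of norm one, and
\[
\big|\ii(f\beta,\alpha)-s\,\ii(\beta,\nu^-)\,\ii(\nu^+,\alpha)\big|\le\theta s\|\alpha\|\|\beta\|\qquad\text{for all }\alpha,\beta\in\ML(W).
\]
\end{defn}

Then $f^{-1}$ has the same property with data $(s,\nu^-,\nu^+)$, and $s\asymp|f|$ if $\theta\le1/2$.

\begin{lem}\label{lem-rank}
Let $\nu,y$ have norm one, with $\ii(\nu,y)\ge c>0$. Suppose that for each $\beta\in M$ there is $c_\beta\ge0$ with $\|f\beta-c_\beta\nu\|\le\theta|f|$. If $\theta$ is small in terms of $c$, then $f$ has rank one up to $C\theta$, with $\nu^+=\nu$ and $\nu^-=f^{-1}y/\|f^{-1}y\|$. Here $C$ depends only on $c$ and $W$.
\end{lem}

\begin{proof}
For $\beta\in M$ and any $\alpha$ we have $\ii(f^{-1}\alpha,\beta)=c_\beta\,\ii(\nu,\alpha)+O(\theta|f|\|\alpha\|)$. Comparing with the case $\alpha=y$ and using Lemma~\ref{lem-DT}(3), we get
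\[
f^{-1}\alpha=\frac{\ii(\nu,\alpha)}{\ii(\nu,y)}\,f^{-1}y+O(\theta|f|\|\alpha\|).
\]
Taking the supremum over $\|\alpha\|=1$ shows that $s=\|f^{-1}y\|/\ii(\nu,y)$ is comparable to $|f|$.
\end{proof}

\begin{lem}\label{lem-generic}
There is $C$ such that, for every $\theta>0$ and all sufficiently large $L$, at least $L^{h_W}/C$ elements $f\in\PMod(W)$ have rank one up to $\theta$ and satisfy $L/C\le|f|\le CL$.
\end{lem}

\begin{proof}
View $\varsigma=\sum_{\beta\in M}\beta$ as a filling geodesic current. We use the following form of Mirzakhani's counting theorem, due to Erlandsson and Souto \cite[Chapter 8]{ES22}: the counting measure on the points $f\varsigma/L$, $f\in\PMod(W)$, divided by $L^{h_W}$, converges weakly on the space of currents to a positive multiple of $\vol$. In particular, the set $\mathcal S_L=\{f:L\le\ii(f\varsigma,\varsigma)\le2L\}$ has $\asymp L^{h_W}$ elements. They satisfy $|f|\asymp L$.

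Fix $\theta'>0$. We claim that for all but $o(L^{h_W})$ elements of $\mathcal S_L$ there are a unit lamination $\nu$ and numbers $c_\beta\ge0$ with $\|f\beta-c_\beta\nu\|\le\theta'|f|$ for all $\beta\in M$. Otherwise, along a subsequence, the exceptional elements give a nonzero limit measure dominated by a multiple of $\vol$. Its support contains an arational uniquely ergodic lamination $\nu$, by \cite{Mas82,Vee82}. So there are exceptional $f_n\in\mathcal S_{L_n}$ with $f_n\varsigma/L_n\to\nu$. After passing to a subsequence, each $f_n\beta/L_n$ converges to a lamination that is at most $\nu$, hence to a multiple of $\nu$. This is a contradiction.

The lemma now follows from Lemma~\ref{lem-rank}, with $y$ chosen so that $\ii(\nu,y)=1$.
\end{proof}

\subsection{Constructing loops}
The point of the next statement is that the loss $\kappa\chi$ in the growth exponent is small compared with the exponent $\chi$ of the error.

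\begin{prop}\label{prop-loops}
Let $\delta$ be a curve in $W$. There is a compact set $\mathcal K\subset\ML(W)$, each element of which fills $W$ together with $\delta$, with the following property. For every $\kappa>0$ and all sufficiently small $\chi>0$, there are a finite set $\mathcal A\subset\PMod(W)$ and a constant $C$ such that for all large $\sigma$ there is $\mathcal F(\sigma)\subset\PMod(W)$ satisfying:
\begin{enumerate}
\item $\#\mathcal F(\sigma)\ge\sigma^{h_W-\kappa\chi}$;
\item each $f\in\mathcal F(\sigma)$ is a product of at most $C\log\sigma$ elements of $\mathcal A$;
\item each $f\in\mathcal F(\sigma)$ has rank one up to $\sigma^{-\chi}$, with $\sigma/C\le s\le C\sigma$ and $\nu^\pm\in\mathcal K$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose arational unit laminations $x_0\in U$ and $y_0\in U^*$ with $\ii(x_0,y_0)>0$. Let $B^+\subset U$ and $B^-\subset U^*$ be closed balls around them in the unit sphere. Take the balls so small that every element of $B^+\cup B^-$ fills with $\delta$ and intersects every curve of $M$, and every pair in $B^+\times B^-$ fills. Put $\mathcal K=B^+\cup B^-$, and let $\Omega^\pm$ be the cone over $B^\pm$ without its apex. In Steps 1 and 2, constants are independent of the parameters $\theta$ and $L$.

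\smallskip
\textbf{Step 1: an alphabet.} The action of $\PMod(W)$ on $\PML(W)$ is minimal. So there is a finite set $F$ such that every point is moved by some element of $F$ into the concentric half-ball of $B^+$, and likewise for $B^-$. Multiply each element given by Lemma~\ref{lem-generic} on the left by an element of $F$ and on the right by an element of $F^{-1}$. This device is modelled on Yang's extension lemma \cite{Yan19}. For any $\theta$ and all large $L$, we obtain at least $L^{h_W}/C$ elements $a$ that have rank one up to $\theta$, with $s\asymp L$ and with $\nu^\pm$ in the half-balls. If $\theta$ is small, then
\[
a(\Omega^+\cup M)\subset\Omega^+,\qquad a^{-1}\Omega^-\subset\Omega^-,
\]
and on these sets $a$ and $a^{-1}$, respectively, multiply norms by a factor $\asymp L$.

Suppose that $a\Omega^+$ meets $a'\Omega^+$ for two such elements. Then $a'^{-1}a$ maps an element of $B^+$ to an element of $\Omega^+$ of norm $\asymp1$. It also maps $a^{-1}y_0/L$ to $a'^{-1}y_0/L$, and these are elements of $\Omega^-$ of norm $\asymp1$. By compactness, $\|\alpha\|\asymp\ii(\alpha,x)+\ii(\alpha,y)$ uniformly for $(x,y)\in B^+\times B^-$. Hence $|a'^{-1}a|\le C$. We may therefore select a set $\mathcal A$ of at least $L^{h_W}/C$ of these elements such that the cones $a\Omega^+$ are pairwise disjoint. Then a product of at least $n$ letters of $\mathcal A$ determines its first $n$ letters.

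\smallskip
\textbf{Step 2: contraction.} For $y\in\Omega^-$, the function $\ii(a\,\cdot\,,y)=\ii(\cdot,a^{-1}y)$ is linear on $U$. By Lemma~\ref{lem-chart}(2), $a$ therefore acts on $\Omega^+$ by a linear map $\hat a$ of $V$. On the open set of points of $\Omega^+$ with norm between $1$ and $2$, this map is within $C\theta L$ of the rank one map $x\mapsto s\,\ii(x,\nu^-)\nu^+$. So $\|\wedge^2\hat a\|\le C\theta L^2$.

A product of $n$ letters thus multiplies exterior products by at most $(C\theta L^2)^n$, and multiplies norms in $\Omega^+$ by at least $(L/C)^n$. So it maps $\Omega^+$ into a cone of angular diameter at most $C(C\theta)^n$. A product $f$ of more than $n$ letters maps $M$ into such a cone. By Lemma~\ref{lem-rank} with $y=y_0$, it has rank one up to $C(C\theta)^n$, with $\nu^\pm\in B^\pm$.

\smallskip
\textbf{Step 3: the parameters.} Let $C_1$ be a constant with $|a|\le C_1L$ for all letters, and put $\ell=\log(C_1L)$ and $n=\lfloor(\log\sigma)/\ell\rfloor$. Fix a letter $a_0$. Let $\mathcal F(\sigma)$ consist of the elements $f=a_1\cdots a_na_0^{n'}$, where $a_1,\dots,a_n\in\mathcal A$ are arbitrary and $n'\ge1$ is least such that $|f|\ge\sigma$. Then $|f|\le C_1L\sigma$, and (2) holds because each letter expands $\Omega^+$. Up to factors that do not depend on $\sigma$, the number of these elements is at least $\sigma^{h_W-C_2/\ell}$, and their error is at most $\sigma^{-\log(1/C_3\theta)/\ell}$. Here $C_2$ and $C_3$ are independent of $\theta$ and $L$. Choose $\theta$ with $\log(1/C_3\theta)\ge4C_2/\kappa$, and then $L$ with $\ell=2C_2/(\kappa\chi)$. This $L$ is as large as required when $\chi$ is small. The two exponents become $h_W-\kappa\chi/2$ and at most $-2\chi$, which gives (1) and (3).
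\end{proof}

\section{Construction of the tree}\label{sec-tree}

We return to $\Sigma$. Fix $2\le k\le\xi$, and put $j=\lfloor k/2\rfloor$ and $b=k-j$.

\subsection{Regions, loops and bridges}

\begin{lem}
There is a multicurve $\gamma$ with $j$ components whose complement has exactly $b$ components $W_1,\dots,W_b$ of positive complexity.
\end{lem}

\begin{proof}
From a surface of complexity at least $3$ one can cut off, along one curve, a one-holed torus or a four-holed sphere. The remaining piece has complexity smaller by $2$. If $k=2j+1$, do this $j$ times. If $k=2j$, do it $j-1$ times. The remaining piece then has complexity at least $2$. Cut it along a non-separating curve if it has positive genus, and along a curve surrounding two holes otherwise.
\end{proof}

Write $h_l=\dim\ML(W_l)$, so that $\sum_lh_l=h-2j$. Choose a curve $\delta_l$ in $W_l$ for $l\le b$, and let $\delta_{b+1},\dots,\delta_k$ be the components of $\gamma$. Extend $\delta_1,\dots,\delta_k$ to a pants decomposition $P$. We use its coordinates, indexed so that $P_l=\delta_l$ for $l\le k$. By Lemma~\ref{lem-DT}, each inclusion $\ML(W_l)\subset\ML$ is bi-Lipschitz.

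\smallskip
\noindent\textbf{The bridge.} For $i>b$, let $\phi_i$ be the Dehn twist about a curve that crosses $\delta_i$ and no other curve of $P$. Put $\phi=\phi_{b+1}\cdots\phi_k$. Since $\phi_i$ fixes the other curves of $P$,
\begin{equation}\label{eq-bridge}
\phi\delta_i=\delta_i\quad(i\le b),\qquad \ii(\phi\delta_i,\delta_i)>0\quad(i>b),\qquad \ii(\phi\delta_i,\delta_l)=0\quad(l>i>b).
\end{equation}

\noindent\textbf{The loops.} Fix $\eta\in(0,1)$. Apply Proposition~\ref{prop-loops} to each pair $(W_l,\delta_l)$, with $\kappa=\eta^2$ and a common $\chi\in(0,1)$. We get compact sets $\mathcal K_l$, alphabets $\mathcal A_l$ and families $\mathcal F_l(\sigma)$. Lift each letter of $\mathcal A_l$ to a mapping class of $\Sigma$ supported in $W_l$. Lift $f\in\mathcal F_l(\sigma)$ to the corresponding product $\tilde f$ of at most $C\log\sigma$ lifted letters.

Given large numbers $\sigma_1,\dots,\sigma_k$, a \emph{loop} of size $(\sigma_l)$ is a mapping class
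\[
A=\prod_{l>b}T_{\delta_l}^{s_l}\ \prod_{l\le b}\tilde f_l,\qquad f_l\in\mathcal F_l(\sigma_l),\quad s_l\in\Z\cap[\sigma_l,2\sigma_l].
\]
Different choices give different mapping classes. For $l\le b$, let $(s_l,\nu_l^+,\nu_l^-)$ be the data of $f_l$. For $l>b$, put $\nu_l^\pm=\delta_l$. Thus $s_l\asymp\sigma_l$ for every $l$.

\begin{lem}\label{lem-loop}
Let $\sigma=\max_l\sigma_l$. For every loop $A$ and every $\beta\in\ML$,
\[
A\beta=\sum_{l=1}^ks_l\,\ii(\beta,\nu_l^-)\,\nu_l^++O\big(\sigma^{1-\chi}\|\beta\|\big).
\]
\end{lem}

\begin{proof}
Assume $\|\beta\|=1$, and put $\lambda=\prod\tilde f_l\,\beta$. Let $l>b$, and let $a$ be a lifted letter. The function $\mu\mapsto|t_l(a\mu)|-|t_l(\mu)|$ is Lipschitz and vanishes where $m_l=0$. So it is bounded by $Cm_l(\mu)$. As $a$ preserves $m_l$, we get $m_l(\lambda)=m_l(\beta)\le C$ and $|t_l(\lambda)|\le C\log\sigma$.

Setting these coordinates of $\lambda$ to zero for all $l>b$ produces a lamination $\sum_{l\le b}\lambda_l$ with $\lambda_l\in\ML(W_l)$. By Lemma~\ref{lem-DT},
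\[
\lambda=\sum_{l\le b}\lambda_l+O(\log\sigma),\qquad A\beta=\sum_{l\le b}\lambda_l+\sum_{l>b}s_l\,\ii(\beta,\delta_l)\,\delta_l+O(\log\sigma).
\]
Let $l\le b$, and let $\alpha$ belong to the finite set $M$ for $W_l$. Then $f_l^{-1}\alpha=s_l\,\ii(\nu_l^+,\alpha)\nu_l^-+O(\sigma^{1-\chi})$ in $W_l$, and hence in $\Sigma$. Therefore
\[
\ii(\lambda_l,\alpha)=\ii(\beta,f_l^{-1}\alpha)+O(\log\sigma)=s_l\,\ii(\beta,\nu_l^-)\,\ii(\nu_l^+,\alpha)+O(\sigma^{1-\chi}).
\]
Lemma~\ref{lem-DT}(3) for $W_l$ gives $\lambda_l=s_l\,\ii(\beta,\nu_l^-)\nu_l^++O(\sigma^{1-\chi})$.
\end{proof}

We record two properties that hold uniformly over all loops. By \eqref{eq-bridge} and the compactness of $\mathcal K_l$,
\begin{equation}\label{eq-tri}
\ii(\phi\delta_i,\nu_i^-)\asymp1,\qquad \ii(\phi\delta_i,\nu_l^-)=0\quad\text{for } l>i .
\end{equation}
Moreover, for all $\alpha\in\ML$,
\begin{equation}\label{eq-fill}
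\|\alpha\|\le C\sum_{l=1}^k\big(\ii(\alpha,\delta_l)+\ii(\phi\alpha,\nu_l^-)\big).
\end{equation}
By compactness, it suffices to check that the right side vanishes only for $\alpha=0$. If it vanishes, then $\phi\alpha$ has zero intersection with $\gamma$, so it is a sum of laminations in the $W_l$ and multiples of the components of $\gamma$. It also has zero intersection with every $\nu_l^-$ and every $\phi\delta_l$. The summands in $W_l$ vanish because $\nu_l^-$ and $\delta_l=\phi\delta_l$ fill $W_l$. The others vanish because $\phi\delta_i$ crosses $\delta_i$ for $i>b$.

\subsection{Looping and bridging}
For a mapping class $g$ and $c\in\R_{\ge0}^k$, write
\[
v_i(g)=\frac{g\delta_i}{\|g\delta_i\|},\qquad v(g,c)=\sum_{i=1}^kc_i\,v_i(g)\in\ML .
\]
Let $g_0$ be a high power of a pseudo-Anosov element with attracting lamination in $U$. By north--south dynamics, we may assume $v(g_0,c)\in U$ for all $c\neq0$. As $\Phi$ is linear on $\mathcal B$ and injective on $U$, the vectors $v_i(g_0)$ are linearly independent in $V$.

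From now on, constants may depend on all the choices made so far. They do not depend on the number $N_0$, which is chosen last and is sufficiently large. Put
\[
N_p=(1+\eta)^pN_0\quad(p\ge0),\qquad L_0=\min_i\|g_0\delta_i\|,\qquad L_p=e^{N_p}\quad(p\ge1),
\]
\[
\rho_p=\frac{1}{N_p^{k+2}L_p},\qquad \epsilon_p=\Big(\frac{L_p}{L_{p+1}}\Big)^{\chi/2}\le e^{-\chi\eta N_p/2}.
\]

We build a rooted tree whose vertices are labelled by mapping classes, and we denote a vertex by its label. The root, at level $0$, is $g_0$. Every vertex $g$ of level $p$ will satisfy
\begin{equation}\label{eq-inv}
\|g\delta_i\|\ge L_p\quad(1\le i\le k),\qquad |g|\le N_p^{k+1}L_p .
\end{equation}
In particular $|g|\rho_p\le1/N_p$. The root satisfies \eqref{eq-inv}.

Let $g$ be a vertex of level $p$, and abbreviate $N=N_p$, $L=L_p$, $L'=L_{p+1}$. Put $E=\lceil N^{k+3}\rceil$, $D=\prod_{l\le b}T_{\delta_l}^E$, and
\[
\sigma_l=\frac{N^lL'}{E\,\|g\delta_l\|}\quad(l\le b),\qquad \sigma_l=\frac{N^lL'}{\|g\delta_l\|}\quad(l>b).
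\]
Thus $\sigma_l=N^{O(1)}L'/L$. The \emph{children} of $g$ are the elements
\[
g'=g\,D\,A\,\phi,\qquad A\text{ a loop of size }(\sigma_l).
\]
They are distinct. By Proposition~\ref{prop-loops}(1), their number is at least
\begin{equation}\label{eq-children}
N^{-C}(L'/L)^{h-j-k\kappa\chi}.
\end{equation}
For a child $g'$, define
\[
u_l=\frac{gD\nu_l^+}{\|gD\nu_l^+\|},\qquad w_l(\beta)=s_l\,\|gD\nu_l^+\|\ \ii(\phi\beta,\nu_l^-).
\]
Each $w_l$ extends to a linear functional on $\mathcal B$.

\begin{lem}\label{lem-step}
Every child $g'$ satisfies \eqref{eq-inv} at level $p+1$, and $|g'|\le CN^kL'$. Moreover, for all $\beta\in\ML$:
\begin{enumerate}
\item $w_l(\beta)\asymp N^lL'\,\ii(\phi\beta,\nu_l^-)$, and $w_l$ has norm at most $CN^kL'$;
\item $g^{-1}u_l=\big(1+O(1/N)\big)\,g^{-1}v_l(g)+O(\rho_p/N)$;
\item $\big\|g^{-1}\big(g'\beta-\sum_lw_l(\beta)u_l\big)\big\|\le\epsilon_p\rho_pL'\|\beta\|$;
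\item $w_l(\delta_i)/\|g'\delta_i\|$ equals $1+O(1/N)$ if $l=i$, and is $O(1/N)$ otherwise;
\item $u_i$ and $v_i(g')$ are both within $C/N$ of $v_i(g)$.
\end{enumerate}
\end{lem}

\begin{proof}
For $l>b$ we have $gD\nu_l^+=g\delta_l$. For $l\le b$, inequality \eqref{eq-twist} gives $D\nu_l^+=E\,\ii(\nu_l^+,\delta_l)\delta_l+O(1)$, where $\ii(\nu_l^+,\delta_l)\asymp1$. Since $|g|\le N^{-2}E\|g\delta_l\|$, it follows that
\[
\|gD\nu_l^+\|=\big(1+O(N^{-2})\big)\,E\,\ii(\nu_l^+,\delta_l)\,\|g\delta_l\| .
\]
This yields (1), and also (2) because $1/(EL)\le\rho_p/N$.

Apply Lemma~\ref{lem-loop} to $\phi\beta$, and then apply $D$, which has $|D|\le CE$. The left side of (3) is then at most $N^C(L'/L)^{1-\chi}\|\beta\|$. This proves (3), since $1/\epsilon_p$ exceeds any fixed power of $N$. Applying $g$, we obtain
\begin{equation}\label{eq-main}
\Big\|g'\beta-\sum_lw_l(\beta)u_l\Big\|\le\epsilon_pL'\|\beta\|/N .
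\end{equation}
Hence $|g'|\le CN^kL'\le N_{p+1}^{k+1}L'$. By (1) and \eqref{eq-tri}, $w_i(\delta_i)\asymp N^iL'$, while $w_l(\delta_i)\le CN^{i-1}L'$ for $l\ne i$. So \eqref{eq-main} gives
\[
g'\delta_i=w_i(\delta_i)\big(u_i+O(1/N)\big).
\]
This proves (4) and $\|g'\delta_i\|\ge L'$. Together with (2), it proves (5).
\end{proof}

\subsection{Cells}
Let $a_p=\sum_{p'\ge p}N_{p'}^{-1/2}$ and $I_p=[2-a_p,3+a_p]\subset[1,4]$. The \emph{cell} of a vertex $g$ of level $p$ is the compact set
\[
\CC(g)=\big\{\lambda\in\ML:\ \|g^{-1}(\lambda-v(g,c))\|\le\rho_p\ \text{ for some }c\in I_p^k\big\}.
\]
Any such $c$ is called a \emph{position} of $\lambda$ at $g$. The \emph{enlarged cell} $\CC^+(g)$ is defined in the same way with $2\rho_p$ in place of $\rho_p$. By \eqref{eq-inv}:
\begin{align}
&\|g^{-1}\lambda\|\le C/L_p\ \text{ for }\lambda\in\CC^+(g);\label{eq-small}\\
&\CC^+(g)\text{ contains the ball of radius }N_p^{-2k-3}L_p^{-2}\text{ about each point of }\CC(g).\label{eq-fat}
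\end{align}
By Lemma~\ref{lem-step}(5), $v_i(g)=v_i(g_0)+O(1/N_0)$ for every vertex $g$. So all the $v_i(g)$ and all enlarged cells lie in a fixed compact subset of $U$.

In the next two lemmas, $g'$ is a child of a vertex $g$ of level $p$, and we keep the notation of Lemma~\ref{lem-step}. We write $w=(w_1,\dots,w_k)$.

\begin{lem}\label{lem-nest}
Let $\lambda\in\CC(g')$ have position $c$, and put $\beta=g'^{-1}\lambda$. Then
\[
|w(\beta)-c|\le C/N,\qquad \Big\|\lambda-\sum_lw_l(\beta)u_l\Big\|\le\epsilon_p .
\]
Moreover $\lambda\in\CC(g)$, with a position within $C/N$ of $c$.
\end{lem}

\begin{proof}
We have $\beta=\sum_ic_i\delta_i/\|g'\delta_i\|+O(\rho_{p+1})$, and $N^kL'\rho_{p+1}\le N^{-2}$. So the first estimate follows from Lemma~\ref{lem-step}(1) and (4). The second follows from \eqref{eq-main} and \eqref{eq-small}. By Lemma~\ref{lem-step}(2) and (3), there is $c'=c+O(1/N)$ with
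\[
\|g^{-1}(\lambda-v(g,c'))\|\le C\rho_p(1/N+\epsilon_p)\le\rho_p .
\]
Finally $c'\in I_p^k$, because $C/N\le N^{-1/2}$.
\end{proof}

\begin{lem}\label{lem-key}
For all $\lambda\in\CC^+(g')$ and $\alpha\in\ML$,
\begin{equation}\label{eq-key}
\|\alpha\|\le CN^kL'\,\ii(\lambda,g'\alpha)+C\|g'\alpha\|/L' .
\end{equation}
Consequently, each lamination lies in the enlarged cells of at most $N^C$ children of $g$.
\end{lem}

\begin{proof}
The definition of $\CC^+(g')$ gives
\[
\ii(\lambda,g'\alpha)\ge\sum_i\frac{\ii(\delta_i,\alpha)}{\|g'\delta_i\|}-2\rho_{p+1}\|\alpha\| ,
\]
so that $\sum_i\ii(\delta_i,\alpha)\le CN^kL'\,\ii(\lambda,g'\alpha)+CN^{-2}\|\alpha\|$. The $u_l$ are nonnegative functions of norm one, so $\|\sum_lw_l(\alpha)u_l\|\ge\max_lw_l(\alpha)$. By \eqref{eq-main} and Lemma~\ref{lem-step}(1),
\[
\sum_l\ii(\phi\alpha,\nu_l^-)\le C\|g'\alpha\|/L'+C\epsilon_p\|\alpha\| .
\]
Insert both bounds in \eqref{eq-fill} and absorb the multiples of $\|\alpha\|$. This gives \eqref{eq-key}.

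Suppose that also $\lambda\in\CC^+(g'')$ for another child $g''$. Take $\alpha=g'^{-1}g''\beta$ with $\|\beta\|=1$. Then $\ii(\lambda,g'\alpha)=\ii(g''^{-1}\lambda,\beta)\le C/L'$ by \eqref{eq-small}, and $\|g'\alpha\|\le|g''|\le CN^kL'$. So \eqref{eq-key} gives $|g'^{-1}g''|\le CN^k$, and we conclude by \eqref{eq-poly}.
\end{proof}

\subsection{The ends of the tree}
Let $(g_0,g_1,\dots)$ be an infinite path from the root. By Lemma~\ref{lem-step}(5), the limits $\mu_i=\lim_pv_i(g_p)\in\ML$ exist. They are within $C/N_0$ of the $v_i(g_0)$, so they are linearly independent, uniformly over all paths. An \emph{end point} of the path is a lamination
\[
\lambda=\sum_ic_i\mu_i=\lim_{p\to\infty}v(g_p,c),\qquad c\in[2,3]^k .
\]
Iterating Lemma~\ref{lem-nest} and passing to the limit, we see that $\lambda\in\CC(g_p)$ for every $p$, with a position within $C/N_p$ of $c$.

\begin{prop}\label{prop-ends}
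Every end point is arational, and the ergodic measures on its support are exactly $\mu_1,\dots,\mu_k$, up to scale.
\end{prop}

\begin{proof}
Let $\lambda$ be an end point. The $\mu_i$ have pairwise zero intersection, so the cone that they span lies in $\{\mu:\ii(\lambda,\mu)=0\}$. Conversely, let $\ii(\lambda,\mu)=0$, and put $\alpha_p=g_{p+1}^{-1}\mu$. By \eqref{eq-key},
\[
\|\alpha_p\|\le C\|\mu\|/L_{p+1}\to0 .
\]
Norms of curves are bounded below, so $\mu$ is not a curve. Hence $\lambda$ is arational. By \eqref{eq-main}, $\mu$ is within $C\epsilon_p\|\mu\|$ of $\sum_lw_l(\alpha_p)u_l$. The coefficients here are nonnegative, and therefore bounded. Since $u_l\to\mu_l$ as $p\to\infty$, the lamination $\mu$ lies in the cone spanned by the $\mu_l$.
\end{proof}

\section{Hausdorff dimension of the ends of the tree}\label{sec-dim}

We work in the chart $U\subset V$, where distance and volume are comparable to the Euclidean ones.

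\subsection{Slices}
Since $\omega$ is nondegenerate, there is a $j$-dimensional subspace $Y\subset V$ on which the functionals $\omega(\cdot,v_l(g_0))$, $b<l\le k$, are coordinates. A \emph{slice} is a translate of $Y$. For large $N_0$, the functionals $\omega(\cdot,v_l(g))$, $l>b$, are coordinates on $Y$ uniformly over all vertices $g$. By Lemma~\ref{lem-chart}(3), for every vertex $g$, every slice $\Pi$ and every $a>0$,
\begin{equation}\label{eq-slab}
\operatorname{diam}\big\{\lambda\in\Pi\cap U:\ \ii(\lambda,v_l(g))\le a\text{ for all }l>b\big\}\le Ca .
\end{equation}

\begin{lem}\label{lem-slice}
Let $g$ be a vertex of level $p$, and let $\Pi$ be a slice.
\begin{enumerate}
\item The set $\Pi\cap\CC(g)$ has diameter at most $CL_p^{-2}$.
\item At most $N_p^C(L_{p+1}/L_p)^j$ children of $g$ have a cell that meets $\Pi$.
\item At most $N_p^C$ children of $g$ have a cell that meets a given ball of radius $4L_{p+1}^{-2}$.
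\end{enumerate}
\end{lem}

\begin{proof}
For $\lambda\in\CC(g)$ we have $\ii(\lambda,v_l(g))\le C/L_p^2$, by \eqref{eq-small} and \eqref{eq-inv}. So (1) follows from \eqref{eq-slab}.

Let $g'=gDA\phi$ be a child, and let $l>b$. Both $D$ and $A$ fix $\delta_l$, so $g\delta_l=g'\phi^{-1}\delta_l$. For $\lambda\in\CC^+(g')$ this gives
\[
\ii(\lambda,v_l(g))=\frac{\ii(g'^{-1}\lambda,\phi^{-1}\delta_l)}{\|g\delta_l\|}\le\frac C{L_pL_{p+1}} .
\]
By \eqref{eq-slab}, the enlarged cells of all the children meet $\Pi$ inside a single $j$-dimensional disc of radius $C/(L_pL_{p+1})$. If $\CC(g')$ meets $\Pi$, then $\CC^+(g')\cap\Pi$ contains a disc of radius $N_p^{-C}L_{p+1}^{-2}$, by \eqref{eq-fat}. By Lemma~\ref{lem-key}, each point lies in at most $N_p^C$ of these discs. Comparing $j$-dimensional volumes proves (2). The same argument with $h$-dimensional balls proves (3).
\end{proof}

\subsection{Local volume of a cell}
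A cell is $\epsilon_p$-close to a $k$-dimensional cone. We show that its volume is spread along that cone.

\begin{lem}\label{lem-local}
Let $\lambda_0$ be an end point of a path through a vertex $g'$ of level $p+1$. If $\epsilon_p\le r\le1$, then
\[
\vol\big(\CC(g')\cap B(\lambda_0,3r)\big)\ge N_p^{-C}\,r^k\,L_{p+1}^{-h}.
\]
\end{lem}

\begin{proof}
Write $N=N_p$, $L'=L_{p+1}$. Split the Dehn--Thurston coordinates into $t_1,\dots,t_k$ and the remaining $h-k$ coordinates $z$, among which all $m_i$ are taken positive. Let $\beta(c,z)$ be the lamination with $t_i=c_i/\|g'\delta_i\|$ and remaining coordinates $z$. For a suitable constant $C$, if $|z|\le\rho_{p+1}/C$ and $c\in I_{p+1}^k$, then $g'\beta(c,z)$ lies in $\CC(g')$ and has position $c$.

Fix such a $z$, and put $c^*=w(g'^{-1}\lambda_0)$. By Lemma~\ref{lem-nest}, $c^*$ is within $C/N$ of $[2,3]^k$. So it is at distance at least $N^{-1/2}/C$ from the boundary of $I_{p+1}^k$. By the same lemma, the continuous map $c\mapsto w(\beta(c,z))$ is within $C/N$ of the identity. Apply Brouwer's theorem to
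\[
c\mapsto c-w(\beta(c,z))+c^*
\]
on a cube of radius $C/N$ centred at $c^*$. It gives a point $c_z$ of this cube with $w(\beta(c_z,z))=c^*$. By Lemma~\ref{lem-nest}, both $g'\beta(c_z,z)$ and $\lambda_0$ are within $\epsilon_p$ of $\sum_lc_l^*u_l$.

The map $c\mapsto g'\beta(c,z)$ has Lipschitz constant at most $C|g'|/L'\le CN^k$. Hence $g'\beta(c,z)\in\CC(g')\cap B(\lambda_0,3r)$ whenever $|c-c_z|\le rN^{-k-1}$. Since $g'$ preserves $\vol$, Fubini's theorem bounds the volume in question from below by
\[
\frac1C\,\rho_{p+1}^{h-k}\,\big(rN^{-k-1}\big)^k\prod_{i=1}^k\|g'\delta_i\|^{-1}\ge N^{-C}r^kL'^{-h}.\qedhere
\]
\end{proof}

\subsection{The dimension estimate}

\begin{prop}\label{prop-dim}
The set of end points has Hausdorff dimension at least
\[
h-j+\frac j{2+2\eta}-8k\eta .
\]
\end{prop}

\begin{proof}
Choose a random path by passing at each step to a uniformly chosen child. Independently, choose $c$ uniformly in $[2,3]^k$. Let $\mathbb P$ be the law of the end point $\sum c_i\mu_i$. We bound $\mathbb P(B)$ for a ball $B$ of small radius $r$. Let $B'$ be the concentric ball of radius $4r$.

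Let $p_0$ be the largest integer with $L_{p_0}^2r\le1$, and $p_1$ the least integer with $\epsilon_{p_1-1}\le r$. Write $L_*=L_{p_0}$ and $L=L_{p_1}$. Maximality of $p_0$ gives $L_*^{2+2\eta}r>1$. Minimality of $p_1$ gives $e^{\chi\eta N_{p_1-2}/2}<1/r$. Also $L\ge\epsilon_{p_1-1}^{-2/\chi}>r^{-2}$. Thus
\begin{equation}\label{eq-scales}
L_*\ge r^{-1/(2+2\eta)},\qquad L\le r^{-8/(\chi\eta)},\qquad p_1>p_0 .
\end{equation}
As $N_p$ grows geometrically, $\prod_{p\le p_1}N_p^C=\exp O\big((\log N_{p_1})^2\big)=L^{o(1)}$ as $r\to0$.

Let $\mathcal V$ be the set of vertices of level $p_1$ that lie on some path with an end point in $B$.

\smallskip
\textbf{Step 1: vertices meeting one slice.} Fix a slice $\Pi$. If the cell of a vertex meets $\Pi\cap B'$, then so do the cells of its ancestors, by Lemma~\ref{lem-nest}. Use Lemma~\ref{lem-slice}(3) at the levels $p<p_0$, and Lemma~\ref{lem-slice}(2) at the levels $p_0\le p<p_1$. It follows that at most $L^{o(1)}(L/L_*)^j$ vertices of level $p_1$ have a cell meeting $\Pi\cap B'$. By Lemma~\ref{lem-slice}(1), each such cell meets $\Pi$ in a set of $j$-dimensional volume at most $CL^{-2j}$.

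\smallskip
\textbf{Step 2: the size of $\mathcal V$.} The slices that meet $B'$ form a set of transverse measure at most $Cr^{h-j}$. Integrating Step 1 over them, and using Lemma~\ref{lem-local} for the first inequality, we get
\[
\#\mathcal V\cdot r^kL^{-h-o(1)}\le\sum_{g\in\mathcal V}\vol\big(\CC(g)\cap B'\big)\le r^{h-j}\,L^{-j+o(1)}\,L_*^{-j}.
\]
So $\#\mathcal V\le r^{h-j-k}\,L^{h-j+o(1)}\,L_*^{-j}$.

\smallskip
\textbf{Step 3: the mass of $B$.} By \eqref{eq-children}, the random path passes through a given vertex of level $p_1$ with probability at most $L^{-(h-j)+k\kappa\chi+o(1)}$. Given the entire path, the end point lies in $B$ with probability at most $Cr^k$, because the $\mu_i$ are uniformly independent. Therefore
\[
\mathbb P(B)\le r^{h-j}\,L_*^{-j}\,L^{k\kappa\chi+o(1)}\le r^{\,h-j+j/(2+2\eta)-8k\eta-o(1)},
\]
by \eqref{eq-scales} and $\kappa=\eta^2$. The estimate is uniform in the centre of $B$, and the mass distribution principle completes the proof.
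\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
The case $k=1$ is the theorem of Masur and Veech. Let $k\ge2$ and $j=\lfloor k/2\rfloor$. If $[\lambda]\in\EE_k$, let $\bar\lambda$ be the sum of $\lambda$ and all $k$ ergodic measures on its support. Then $\lambda\le\bar\lambda$, and $[\bar\lambda]\in\DD_j$ by Proposition~\ref{prop-nodes}. By Proposition~\ref{prop-upper}, the cone over $\EE_k$ has dimension at most $h-j/2$. By Propositions~\ref{prop-ends} and~\ref{prop-dim}, with $\eta\to0$, it has dimension at least $h-j/2$. Hence $\HD(\EE_k)=h-1-j/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-depth}]
The upper bound is Proposition~\ref{prop-upper} with $\bar\lambda=\lambda$. If $2j\le\xi$, run the construction with $k=2j$. Every end point is a sum of $k$ ergodic measures with positive weights, so its class lies in $\DD_j$ by Proposition~\ref{prop-nodes}. Proposition~\ref{prop-dim}, with $\eta\to0$, gives $\HD(\DD_j)\ge h-1-j/2$.
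\end{proof}

\end{document}
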